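\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\D}{{\rm d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1:} {\em #2.}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Planar shocks and long-time behavior of\\ Burgers-type equations in all dimensions}
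\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider bounded solutions of $\partial_t u+\partial_{x_1}f(u)=\Delta u$ on $\R^d$, where $f''>0$, without any condition at spatial infinity. We prove that, in every dimension, each bounded steady state is a constant or a planar viscous shock. We then show that every bounded solution is locally close to a constant or a planar shock for almost all times, which answers in all dimensions a question asked by Gallay and Scheel on the line. Both results rest on a substitute for the Cole--Hopf transformation: every bounded entire solution is the $x_1$-derivative of a concave function of space and time. Finally we construct a nonconstant entire solution in the plane whose gradient vanishes at infinity in space-time, so that entire solutions need not converge to shocks when $d\ge2$.
\end{abstract}

\section{Introduction and main results}\label{s:1}

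This paper concerns the long-time dynamics of the viscous conservation law
\begin{equation}\label{SCL}
 \partial_t u+\partial_x f(u)\,=\,\Delta u\,,\qquad z=(x,y)\in\R\times\R^{d-1}\,,
\end{equation}
where $f:\R\to\R$ is smooth with $f''>0$, and $\Delta$ is the Laplacian in all $d$ variables. Up to a linear change of variables, this class contains the convection-diffusion equations $\partial_tu+a\cdot\nabla f(u)=\Delta u$ with $a\in\R^d\setminus\{0\}$, and in particular the scalar Burgers equation $\partial_tu+\sum_j u\,\partial_ju=\Delta u$. Equation \eqref{SCL} defines a semigroup $(\cS_t)_{t\ge0}$ on $L^\infty(\R^d)$. Following Gallay and Scheel \cite{GS}, we denote by $\omega_0(u_0)$ the set of locally uniform limits of sequences $\cS_{t_k}(u_0)$ with $t_k\to+\infty$, and by $\omega(u_0)$ the larger set obtained when arbitrary spatial translations are allowed. Each element of these sets lies on an {\em entire solution}, by which we always mean a bounded solution defined for all $t\in\R$.

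The simplest entire solutions are the constants and the {\em planar shocks}
\begin{equation}\label{planar}
 u(t,z)\,=\,\phi\Bigl(\frac{x+b\cdot y-ct}{1+|b|^2}\Bigr)\,,\qquad
 \phi'\,=\,f(\phi)-f(u_-)-c(\phi-u_-)\,,\qquad \phi(\pm\infty)=u_\pm\,,
\end{equation}
where $u_->u_+$, the speed $c$ is given by the Rankine--Hugoniot formula, and $b\in\R^{d-1}$ is arbitrary. Their stability has been studied since the work of Il'in and Oleinik \cite{IO}; see \cite{DYY} for a sharp criterion when $d=1$ and \cite{Go,HZ,KVW} for localized perturbations when $d\ge2$. For arbitrary bounded data on the line, it is shown in \cite{GS} that $\omega(u_0)$ contains a shock unless it consists of constants, and that $\omega_0(u_0)$ may contain mergers of shocks. The authors ask whether such events are rare, in the sense that the solution is close to constants or shocks for almost all times \cite[Remark~6.3]{GS}.

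We study these questions in any dimension. When $d\ge2$ there is no Cole--Hopf transformation for \eqref{SCL}, even if $f$ is quadratic, and the equilibria no longer solve an ordinary differential equation. Our first result determines all of them.

\begin{thm}\label{t:steady}
Let $d\ge1$. Every bounded solution of $\partial_xf(u)=\Delta u$ on $\R^d$ is a constant or a planar shock.
\end{thm}

Nothing is assumed about the shape or the growth of the level sets, or about the width of the transition layer. The closest earlier results are the Liouville and symmetry theorems of Kenig and Merle \cite{KM1,KM2}, which hold in cylinders, where the transverse variable is confined. For comparison, inviscid shocks need not be planar \cite{Se2}, and the analogous statement for the Allen--Cahn equation, De Giorgi's conjecture, requires monotonicity and fails when $d\ge9$ \cite{Sa,DKW}.

To see the difficulty, suppose that a steady front is located near a graph $x=h(y)$. A formal integration in $x$ shows that $h$ is harmonic, so that we must exclude fronts modeled on harmonic polynomials. The saddle $h=y_1y_2$ is invariant under the scaling of the large-scale equation $\partial_xf(u)=\Delta_yu$, and the delicate case is that of a saddle whose curvature tends to zero extremely slowly at infinity. We exclude it using a monotonicity argument inspired by Monneau's formula for the obstacle problem \cite{Mo}.

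The same rigidity holds for time-dependent fronts of bounded width, in contrast with the bistable reaction-diffusion equation \cite{Ha}.

\begin{cor}\label{c:front}
Let $u$ be a nonconstant entire solution of \eqref{SCL}. Assume that, for each compact interval $J\subset(\inf u,\sup u)$, the set $\{u\in J\}\subset\R^{1+d}$ does not contain arbitrarily large balls. Then $u$ is a planar shock.
\end{cor}

We next turn to general solutions. Let $\Sigma_M$ be the set of all constants and steady planar shocks with values in $[-M,M]$. We use the distance $\dist(u,v)=\sup_z e^{-|z|}|u(z)-v(z)|$, which induces locally uniform convergence on bounded sets.

\begin{thm}\label{t:times}
Let $d\ge1$. For all $M,\epsilon>0$,
\begin{equation}\label{aatimes}
 \lim_{T\to+\infty}\ \sup_{\|u_0\|_{L^\infty}\le M}\ \frac1T\,
 \bigl|\bigl\{t\in[0,T]\,;\,\dist(\cS_t(u_0),\Sigma_M)\ge\epsilon\bigr\}\bigr|\,=\,0\,.
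\end{equation}
In particular, $\omega_0(u_0)$ contains a constant or a planar shock for every $u_0\in L^\infty(\R^d)$. Moreover, every entire solution with $|u|\le M$ satisfies $\dist(u(t),\Sigma_M)\to0$ as $t\to\pm\infty$.
\end{thm}

Replacing $f(u)$ by $f(u)-cu$, we get the same statement in any frame moving along the $x$-axis. Convergence for almost all times was established by Gallay and Slijep\v{c}evi\'c \cite{GSl} for extended dissipative systems, by an energy method that requires $d\le2$. No such restriction appears here, because our proofs rely instead on the following structure theorem.

\begin{thm}\label{t:concave}
For every entire solution $u$ of \eqref{SCL} there exists a smooth concave function $\Phi:\R^{1+d}\to\R$ such that
\begin{equation}\label{HJ}
 \partial_x\Phi\,=\,u\,,\qquad \partial_t\Phi+f(\partial_x\Phi)\,=\,\Delta\Phi\,.
\end{equation}
The derivative $\partial_t\Phi$ and the space-time Hessian of $\Phi$ are bounded in terms of $d$, $f$ and $\|u\|_{L^\infty}$.
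\end{thm}

For Burgers' equation on the line, this follows from the representation $\Phi=-2\log\int e^{-vx/2+v^2t/4}\dd\mu(v)$, which goes back to Kenig, Merle and Karunathilake, see \cite[Section~5]{GS}. In general it is a matrix version of Oleinik's inequality, in the spirit of Hamilton's Harnack estimate \cite{Hm}. The obstacle when $d\ge2$ is that \eqref{HJ} determines $\Phi$ only up to a solution of the heat equation in $(t,y)$, and that $\nabla_y\Phi$ need not be bounded. The right potential has to be selected at $t=-\infty$.

Our last result shows that one feature of the dynamics on the line does not survive. When $d=1$, any nonconstant entire solution converges to a shock as $t\to+\infty$, up to translations \cite[Proposition~4.1]{GS}.

\begin{thm}\label{t:lump}
If $d=2$, equation \eqref{SCL} has a nonconstant entire solution such that $\nabla u(t,z)\to0$ as $|t|+|z|\to\infty$.
\end{thm}

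\noindent\textbf{Outline.} Section~\ref{s:2} collects basic estimates and introduces the stochastic characteristics used throughout. Theorem~\ref{t:concave} is proved in Section~\ref{s:3}. Section~\ref{s:4}, which is the core of the paper, contains the classification of steady states. Theorems~\ref{t:times} and \ref{t:lump} are established in Sections~\ref{s:5} and \ref{s:6}, and some remaining questions are listed in Section~\ref{s:7}.

\section{Properties of entire solutions and characteristics}\label{s:2}

We write $\zeta=(t,z)$, and we denote by $\nabla$ the gradient in $z$, by $D$ the gradient in $\zeta$, and by $e_1$ the unit vector along the $x$-axis. We also set
\[
 \ell(v)\,=\,vf'(v)-f(v)\,,\qquad f(a|b)\,=\,f(a)-f(b)-f'(b)(a-b)\,.
\]
On bounded sets, $f(a|b)$ is comparable to $(a-b)^2$.

\paragraph{A priori bounds and monotonicity.}
By the maximum principle and parabolic regularity, a solution with $|u_0|\le M$ satisfies $|u|\le M$, and each of its derivatives is bounded in terms of $M$ for $t\ge1$. The set $\cE_M$ of entire solutions bounded by $M$ is thus compact in $C^\infty_{\rm loc}$. Given a solution $u$, we define
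\[
 L\,=\,\partial_t+f'(u)\partial_x-\Delta\,.
\]
The identity $L\partial_xu=-f''(u)(\partial_xu)^2$ gives Oleinik's inequality $\partial_xu\le C/t$, so that entire solutions satisfy $\partial_xu\le0$. If $\partial_xu$ vanishes at one point, it vanishes at all earlier times by the strong maximum principle. Then $u$ is a bounded ancient solution of the heat equation, hence a constant. Applying this remark to the limits of $u$ as $x\to\pm\infty$, we see that
\begin{equation}\label{limits}
 \lim_{x\to-\infty}u\,=\,u_-:=\sup u\,,\qquad \lim_{x\to+\infty}u\,=\,u_+:=\inf u\,,
\end{equation}
locally uniformly in $(t,y)$.

\paragraph{Backward characteristics.}
Let $u$ be an entire solution, and let $B$ be a Brownian motion in $\R^d$ with generator $\Delta$, so that $B_s$ has covariance $2sI$. The characteristic issued from $\zeta=(t,z)$ is the process $\zeta_s=(t-s,Z_s)$, where $Z_s=(X_s,Y_s)$ solves
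\[
 \D Z_s\,=\,-f'(V_s)e_1\dd s+\D B_s\,,\qquad V_s=u(\zeta_s)\,,\qquad Z_0=z\,.
\]
If $h$ is smooth, with derivatives of polynomial growth, It\^o's formula reads
\begin{equation}\label{Ito}
 \D h(\zeta_s)\,=\,-Lh(\zeta_s)\dd s+\nabla h(\zeta_s)\cdot\D B_s\,,
\end{equation}
and the last term defines a martingale. We shall use three properties.

\begin{enumerate}[leftmargin=20pt,itemsep=2pt,label=\alph*)]
\item {\em Convergence.} The bounded martingale $V_s$ converges almost surely to a random variable $V$, so that $X_s/s\to-f'(V)$. We have $u(\zeta)=\E V$ and
\begin{equation}\label{variance}
 2\,\E\int_0^\infty|\nabla u(\zeta_s)|^2\dd s\,=\,\Var V\,\le\,(u_--u(\zeta))(u(\zeta)-u_+)\,.
\end{equation}
\item {\em Monotonicity.} Characteristics issued from $\zeta$ and $\zeta+e_1$ and driven by the same $B$ remain ordered in $x$. Their limits $V$ and $V'$ therefore satisfy $V\ge V'$.
\item {\em Asymptotic independence.} As $R\to\infty$, the pair formed by $V$ and the Brownian motion $(R^{-1/2}B_{R\theta})_{\theta\ge0}$ converges in law to an independent pair. Indeed, $V$ is close to $V_s$ for some fixed large $s$, and $V_s$ is independent of the increments of $B$ after time $s$.
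\end{enumerate}

\paragraph{Potentials.}
A {\em potential} of $u$ on a time interval is a smooth solution $\Phi$ of \eqref{HJ} whose derivatives have polynomial growth in $z$, locally uniformly in time. Differentiating \eqref{HJ}, we find
\begin{equation}\label{LPhi}
 L\Phi=\ell(u)\,,\qquad L\,D\Phi=0\,,\qquad L\,D^2\Phi=-f''(u)\,Du\otimes Du\,.
\end{equation}
In particular
\begin{equation}\label{cost}
 \cC_s\,:=\,\Phi(\zeta_s)+\int_0^s\ell(V_r)\dd r\,=\,\Phi(\zeta)+\int_0^s\nabla\Phi(\zeta_r)\cdot\D B_r
\end{equation}
is a martingale. It is the total cost along the optimal trajectory in the stochastic control interpretation of \eqref{HJ}, see \cite{FS}.

\section{Representation of entire solutions via concave potentials}\label{s:3}

We prove the following more precise form of Theorem~\ref{t:concave}.

\begin{prop}\label{p:rep}
Every entire solution $u$ has a potential $\Phi$ on $\R^{1+d}$ such that, for all $\zeta$,
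\begin{equation}\label{rep}
 \partial_t\Phi(\zeta)\,=\,-\E f(V)\,,\qquad
 D^2\Phi(\zeta)\,=\,-\E\int_0^\infty\bigl(f''(u)\,Du\otimes Du\bigr)(\zeta_s)\dd s\,.
\end{equation}
The Hessian $D^2\Phi$ is bounded uniformly for $u\in\cE_M$, and it tends to zero as $x\to-\infty$ for fixed $(t,y)$.
\end{prop}

The idea is to read off the spatial Hessian from the martingale \eqref{cost}, which involves no derivative of $\Phi$ other than $u$ and can therefore be controlled at large scales.

\begin{lem}\label{l:hermite}
If $\Phi$ is a potential of $u$ on $[t-s,t]$ and $\zeta=(t,z)$, then
\begin{equation}\label{hermite}
 \nabla^2\Phi(\zeta)+\E\int_0^s\Bigl(1-\frac rs\Bigr)^2\bigl(f''(u)\nabla u\otimes\nabla u\bigr)(\zeta_r)\dd r
 \,=\,\frac1{4s^2}\,\E\bigl[\cC_s\,(B_s\otimes B_s-2sI)\bigr]\,.
\end{equation}
\end{lem}

\begin{proof}
By It\^o's isometry, the $(i,j)$ entry of the last expectation is
\[
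 2\int_0^s\E\bigl[\partial_i\Phi(\zeta_r)B^j_r+\partial_j\Phi(\zeta_r)B^i_r\bigr]\dd r\,.
\]
Since $\partial_i\Phi(\zeta_r)$ is a martingale, a second application of the isometry turns this into $8\int_0^s(s-r)\,\E\,\partial_i\partial_j\Phi(\zeta_r)\dd r$. Finally, \eqref{Ito} and \eqref{LPhi} give
\[
 \E\,\nabla^2\Phi(\zeta_r)=\nabla^2\Phi(\zeta)+\E\int_0^r\bigl(f''(u)\nabla u\otimes\nabla u\bigr)(\zeta_{r'})\dd r'\,,
\]
and \eqref{hermite} follows from Fubini's theorem.
\end{proof}

The next lemma shows that, in the limit, the right-hand side of \eqref{hermite} does not depend on the starting point.

\begin{lem}\label{l:blowdown}
Let $\theta>0$ and $R_k\to\infty$, and let $\Phi_k$ be potentials of $u$ for $t\ge-2\theta R_k$. Assume that, on $\{|t|<2\theta\}$, the functions $R_k^{-1}\Phi_k(R_kt,R_kx,R_k^{1/2}y)$ are bounded by $C(1+|x|+|y|^2)$ and converge locally uniformly to a function $\bar\Phi$. Define
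\[
 \psi_v(\sigma,y)\,=\,\bar\Phi\bigl(-\sigma,-\sigma f'(v),y\bigr)+\sigma\ell(v)\,.
\]
Then, for every starting point $\zeta$ and every $v$ in the support of the law of $V$,
\begin{equation}\label{caloric}
 \bar\Phi(0,0,\cdot)\,=\,e^{\theta\Delta_y}\psi_v(\theta,\cdot)\,.
\end{equation}
Moreover, if $H$ is the Hessian at the origin of the function $(x,y)\mapsto\bar\Phi(0,0,y)$, then
\begin{equation}\label{hesslim}
 \lim_{k\to\infty}\nabla^2\Phi_k(\zeta)\,=\,H-\E\int_0^\infty\bigl(f''(u)\nabla u\otimes\nabla u\bigr)(\zeta_s)\dd s\,.
\end{equation}
\end{lem}

\begin{proof}
Let $\cC^k$ be the martingale \eqref{cost} associated with $\Phi_k$, and let $W^k_\sigma$ be the $y$-component of $R_k^{-1/2}B_{R_k\sigma}$. By property a) and the growth bound,
\begin{equation}\label{costlim}
 R_k^{-1}\cC^k_{R_k\sigma}-\psi_V(\sigma,W^k_\sigma)\,\longrightarrow\,0\quad\hbox{in }L^2\,,\qquad 0<\sigma\le\theta\,.
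\end{equation}
For $\sigma<\theta$, the increment $\cC^k_{R_k\theta}-\cC^k_{R_k\sigma}$ is orthogonal to all bounded continuous functions of $(V_{R_k\sigma},W^k_\sigma)$. Passing to the limit with the help of property c), we obtain $\psi_v(\sigma,\cdot)=e^{(\theta-\sigma)\Delta_y}\psi_v(\theta,\cdot)$ for almost every $v$ with respect to the law of $V$. By continuity this holds on the whole support, and the limit $\sigma\to0$ gives \eqref{caloric}.

We now apply \eqref{hermite} with $s=R_k\theta$. The heat kernel $\Gamma_\theta$ of $\R^d$ satisfies $\nabla^2\Gamma_\theta(z)=(4\theta^2)^{-1}(z\otimes z-2\theta I)\Gamma_\theta(z)$. By \eqref{costlim} and property c), the right-hand side of \eqref{hermite} thus converges to the average over $v$ of the Hessian of $e^{\theta\Delta_y}\psi_v(\theta,\cdot)$ at the origin. This equals $H$ by \eqref{caloric}. The integral in \eqref{hermite} converges by \eqref{variance}.
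\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:rep}]
We proceed in two steps.

\step{1}{The spatial Hessian}
For $t\ge-R$, the formula
\[
 \Phi^R(t,x,y)\,=\,\int_0^xu(t,x',y)\dd x'-\int_{-R}^te^{(t-t')\Delta_y}\bigl(f(u)-\partial_xu\bigr)(t',0,y)\dd t'
\]
defines a potential of $u$, with $|\Phi^R|\le C(R+|x|)$ for $|t|\le R$. Since $(\partial_t-\Delta)\Phi^R=-f(u)$ is bounded, Duhamel's formula gives $|\nabla_y\Phi^R|\le C(R+|x|)(t+R)^{-1/2}$. The functions $R^{-1}\Phi^R(Rt,Rx,R^{1/2}y)$ are therefore uniformly Lipschitz in space on compact subsets of $\{|t|<1\}$ and, by Duhamel's formula again, uniformly H\"older continuous in time. So Lemma~\ref{l:blowdown} applies with $\theta=1/2$ along some sequence $R_k\to\infty$.

We subtract from $\Phi^{R_k}$ the polynomial $\frac12z\cdot Hz+t\tr H$, which solves the heat equation and does not depend on $x$. We also subtract an affine function of $y$, so that the resulting potentials vanish at the origin together with their $y$-derivatives. By \eqref{hermite} with $s=R_k/2$, their spatial Hessians are locally uniformly bounded, and so are their time derivatives by \eqref{HJ}. As their differences solve the heat equation, a subsequence converges in $C^\infty_{\rm loc}$ to a solution $\Phi$ of \eqref{HJ}. By \eqref{hesslim}, the spatial Hessian of $\Phi$ is given by \eqref{rep}. Taking the trace and applying \eqref{Ito} to $f(u)$, we obtain
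\[
 \partial_t\Phi(\zeta)\,=\,-f(u(\zeta))-\E\int_0^\infty\bigl(f''(u)|\nabla u|^2\bigr)(\zeta_s)\dd s\,=\,-\E f(V)\,.
\]
Thus $\partial_t\Phi$ and $\nabla^2\Phi$ are bounded. By \eqref{LPhi} and interior estimates, so are all their derivatives, uniformly for $u\in\cE_M$.

\step{2}{The time derivatives}
Let $h=\partial_j\partial_t\Phi$, where $\partial_j$ is a spatial derivative. Since $\partial_t\Phi(\zeta_s)$ is a bounded martingale, $h(\zeta_s)$ is square integrable with respect to $\D s\dd\Prob$. The same is true of $\nabla h(\zeta_s)$, by \eqref{Ito}, \eqref{variance} and the identity
\[
 L(h^2)\,=\,-2f''(u)\,h\,\partial_tu\,\partial_ju-2|\nabla h|^2\,.
\]
As $\partial_t^2\Phi=\Delta\partial_t\Phi-f'(u)\partial_x\partial_t\Phi$, all components of $D\partial_t\Phi(\zeta_s)$ are square integrable, and $\partial_tu(\zeta_s)$ is one of them. Hence the integral in \eqref{rep} converges absolutely, and $\E\,D\partial_t\Phi(\zeta_s)\to0$ along a sequence $s\to\infty$. The remaining entries of \eqref{rep} now follow from \eqref{Ito} and \eqref{LPhi}.

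Finally, \eqref{limits} and \eqref{variance} show that $\nabla^2\Phi\to0$ and $\partial_t\Phi\to-f(u_-)$ as $x\to-\infty$, locally uniformly in $(t,y)$. By interpolation, $D\partial_t\Phi\to0$ as well.
\end{proof}

\begin{rem}\label{r:lip}
Any potential on $\R^{1+d}$ with bounded spatial gradient satisfies \eqref{rep}. Indeed $\cC_s-\cC_0=O(s^{1/2})$ in $L^2$ in that case, so that the right-hand side of \eqref{hermite} tends to zero as $s\to\infty$.
\end{rem}

\section{Classification of steady states}\label{s:4}

Theorem~\ref{t:steady} is elementary when $d=1$. In this section $d\ge2$, $u$ is a nonconstant bounded steady state, and $\Phi$ is given by Proposition~\ref{p:rep}. By \eqref{rep} the function $\partial_t\Phi$ is constant, and after adding a constant to $f$ we can assume that it vanishes. Thus $\Phi=\Phi(z)$ is concave and
\begin{equation}\label{steady}
 \Delta\Phi\,=\,f(u)\,,\qquad u=\partial_x\Phi\,,\qquad |\Phi(x,y)|\le C(1+|x|+|y|^2)\,.
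\end{equation}
Since $\E f(V)=0$ for every starting point, the Markov property implies that $f(V)=0$ almost surely. Now $f$ has at most two zeros, $V\in[u_+,u_-]$, and $u=\E V$ takes all values in $(u_+,u_-)$ and no others. It follows that
\[
 f(u_\pm)=0\,,\qquad f'(u_+)<0<f'(u_-)\,,
\]
and that $V$ takes each of the values $u_\pm$ with positive probability. We denote
\[
 P\,=\,\nabla_y\Phi\,,\qquad Q_\rho\,=\,\{|x|\le\rho^2,\ |y|\le\rho\}\,.
\]
Our goal is to show that $P$ is an affine function of $u$.

\subsection{Behavior at large scales}

\begin{lem}\label{l:flat}
As $\rho\to\infty$, we have $\rho^{-2}\Phi(\rho^2x,\rho y)\to\min(u_-x,u_+x)$ locally uniformly. Consequently $u(\rho^2x,\rho y)\to u_\pm$ locally uniformly in $\{\pm x>0\}$, and $\sup_{Q_\rho}|P|=o(\rho)$.
\end{lem}

\begin{proof}
The rescaled functions are concave and locally bounded. Any limit point $\bar\Phi$ satisfies $\bar\Phi(x,0)=\min(u_-x,u_+x)$ by \eqref{limits}, and $|\bar\Phi(0,y)|\le C|y|^2$. We apply Lemma~\ref{l:blowdown} with $v=u_\pm$ and any $\theta>0$. The concave function $\psi_v(\theta,\cdot)$ vanishes at the origin, and its Gaussian average vanishes too by \eqref{caloric}. Equality in Jensen's inequality forces it to be affine. By \eqref{caloric} it then coincides with $\bar\Phi(0,\cdot)$, hence is zero. This identifies $\bar\Phi$, and the other assertions follow by concavity.
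\end{proof}

We next describe, at the same scales, the time-independent solutions of $Lh=0$. Examples are $1$, $u$, and the components of $y$ and $P$. Let $\pi=(u_--u)/(u_--u_+)$.

\begin{lem}\label{l:harm}
Let $\rho_k\to\infty$ and $0\le\nu<2$. Assume that $h_k=h_k(z)$ satisfy $Lh_k=0$ and $\sup_{Q_{\lambda\rho_k}}|h_k|\le C\lambda^\nu$ for all $\lambda\ge1$. Then there exist affine functions $A_\pm(y)$, which are constant if $\nu<1$, such that along a subsequence
\begin{equation}\label{harmlim}
 h_k(\rho_k^2x,\rho_ky)-A_-(y)-\pi(\rho_k^2x,\rho_ky)\bigl(A_+(y)-A_-(y)\bigr)\,\longrightarrow\,0\,,
\end{equation}
locally uniformly in $\R^d$.
\end{lem}

\begin{proof}
The function $\tilde h(t,x,y)=h_k(x\mp t,y)$ solves $a\,\partial_t\tilde h=\Delta\tilde h$ with $a=\mp f'(u(x\mp t,y))$. By the Krylov--Safonov theorem \cite{KS}, bounded solutions of such an equation obey a scale-invariant interior H\"older estimate in parabolic cylinders, with constants depending only on $d$ and on positive upper and lower bounds for $a$. In view of Lemma~\ref{l:flat}, the functions $h_k(\rho_k^2x,\rho_ky)$ are therefore equicontinuous on compact subsets of $\{\pm x>0\}$. A subsequence converges there to a viscosity solution, hence a classical solution, of $f'(u_\pm)\partial_xh=\Delta_yh$. This limit is an ancient solution of the heat equation, with time variable $\mp x$, which grows less than quadratically in the parabolic distance. It is thus an affine function $A_\pm(y)$, and a constant if $\nu<1$.

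It remains to prove \eqref{harmlim} along points $z_k$ such that $(\rho_k^{-2}x_k,\rho_k^{-1}y_k)\to(0,y)$. We follow the characteristic issued from $z_k$ up to time $s=\theta\rho_k^2$, where $\theta\in(0,1)$. We have $X_s=-\int_0^sf'(V_r)\dd r+o(s)$ in $L^1$, so that Lemma~\ref{l:flat} and \eqref{steady} give
\[
 \cC_s\,=\,\min_\pm\int_0^sf(u_\pm|V_r)\dd r+o(s)\quad\hbox{in }L^1\,.
\]
As $\E\,\cC_s=\Phi(z_k)=o(s)$, the minimum is $o(s)$ in $L^1$. The distance from $X_s/s$ to $\{-f'(u_-),-f'(u_+)\}$ thus tends to zero in probability. Denoting $p_\pm=\Prob(\pm X_s>0)$, we infer from the first part of the proof and the growth bound that
\[
 h_k(z_k)\,=\,\E h_k(Z_s)\,=\,p_-A_-(y)+p_+A_+(y)+O(\theta^{1/2})+o(1)\,.
\]
Similarly $u(z_k)=p_-u_-+p_+u_++o(1)$, which means that $p_+=\pi(z_k)+o(1)$. We conclude by letting $k\to\infty$ and then $\theta\to0$.
\end{proof}

A compactness argument of the type used in homogenization \cite{AL} now gives a linear Liouville theorem.

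\begin{lem}\label{l:liouville}
If $h=h(z)$ satisfies $Lh=0$ and $\sup_{Q_\rho}|h|=O(\rho^\nu)$ for some $\nu\in(0,1)$, then $h=a+bu$ for some constants $a,b$.
\end{lem}

\begin{proof}
For $\rho\ge1$, choose $a_\rho,b_\rho$ so that $h_\rho=h-a_\rho-b_\rho u$ vanishes at the two points $(\pm\rho^2,0)$, and let $m(\rho)=\sup_{Q_\rho}|h_\rho|$. Since $u(-\rho^2,0)-u(\rho^2,0)$ is bounded away from zero, we have $m(\rho)\le C\rho^\nu$. Evaluating $h_{\rho'}$ at $(\pm\rho^2,0)$, we also find that $\sup_{Q_{\rho'}}|h_\rho|\le Cm(\rho')$ whenever $\rho'\ge\rho$. If the conclusion fails, then $m(\rho)>0$ for all large $\rho$. Given $\nu'\in(\nu,1)$, we can then choose $\rho_k\to\infty$ such that $m(\lambda\rho_k)\le2\lambda^{\nu'}m(\rho_k)$ for all $\lambda\ge1$. Lemma~\ref{l:harm} applies to $h_{\rho_k}/m(\rho_k)$, and the constants $A_\pm$ vanish by our normalization. So the supremum of $|h_{\rho_k}|/m(\rho_k)$ over $Q_{\rho_k}$ tends to zero, whereas it equals $1$.
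\end{proof}

\subsection{Reduction to a decay estimate}

Lemma~\ref{l:flat} gives $P=o(\rho)$, while Lemma~\ref{l:liouville} requires $P=O(\rho^\nu)$ with $\nu<1$. To close this gap we consider the excess
\[
 E(\rho)\,=\,\rho^{-1}\min_A\,\sup_{Q_\rho}|P(x,y)-A(y)|\,,\qquad \bar E(\rho)\,=\,\sup_{\rho'\ge\rho}E(\rho')\,,
\]
where the minimum is taken over affine maps $A$ of $\R^{d-1}$. We denote a minimizer by $A_\rho$. Note that $\bar E(\rho)\to0$ as $\rho\to\infty$, and that
\begin{equation}\label{Adiff}
 |A_{2\rho}(y)-A_\rho(y)|\,\le\,C\bar E(\rho)\,(\rho+|y|)\,.
\end{equation}

\begin{prop}\label{p:decay}
There exists $\Lambda>1$ such that $\bar E(\Lambda\rho)\le\frac12\bar E(\rho)$ for all $\rho\ge\Lambda$.
\end{prop}

We first show how our rigidity results follow.

\begin{proof}[Proof of Theorem~\ref{t:steady}]
By Proposition~\ref{p:decay}, $\bar E(\rho)=O(\rho^{-\kappa})$ for some $\kappa\in(0,1)$. By \eqref{Adiff}, the linear part of $A_\rho$ converges at the rate $\rho^{-\kappa}$ along dyadic values of $\rho$, and its limit is zero because $P=o(\rho)$. Since $|A_\rho(0)|\le|P(0)|+\rho E(\rho)$, we get $\sup_{Q_\rho}|P|=O(\rho^{1-\kappa})$. Lemma~\ref{l:liouville} gives $P=a+bu$ with $a,b\in\R^{d-1}$, hence $\nabla_yu=b\,\partial_xu$. So $u$ is a function of $x+b\cdot y$, and $f(u)=\Delta\Phi=(1+|b|^2)\partial_xu$. This is \eqref{planar} with $c=0$.
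\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:front}]
Let $u$ be as in the corollary. By \eqref{variance}, there is almost surely a sequence $s_j\to\infty$ with $\partial_xu(\zeta_{s_j})\to0$. Any limit of the translates $u(\zeta_{s_j}+\cdot)$ is an entire solution whose $x$-derivative vanishes at the origin, and is therefore the constant $V$. The assumption thus implies that $V\in\{u_-,u_+\}$. Hence $f(V)=f(u_-)+c(V-u_-)$, where $c$ is the Rankine--Hugoniot speed, and \eqref{rep} gives $\partial_tu+c\,\partial_xu=0$. We conclude by applying Theorem~\ref{t:steady} to the flux $f(u)-cu$.
\end{proof}

\subsection{A monotonicity argument}

This subsection is devoted to the proof of Proposition~\ref{p:decay}. We follow the mass $G$ enclosed between two curves which approximate the characteristics on either side of the front. This quantity solves a heat equation with a source, and the source acts mainly where the front crosses one of the curves. There $G$ is close to one of its two extreme values, and the source has the same sign as in a double obstacle problem. This sign will prevent the curvature of the front from decreasing as the scale increases.

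We argue by contradiction. If the proposition fails, there exist $\rho_k\ge k$ and $s_k\ge(k\rho_k)^2$ such that
\begin{equation}\label{contra}
 E(\sqrt{s_k})\,>\,\epsilon/2\,,\qquad\hbox{where}\quad\epsilon=\epsilon_k:=\bar E(\rho_k)\,.
\end{equation}
We have $\epsilon\to0$. Since $\rho E(\rho)$ is nondecreasing and not identically zero, we also have $\epsilon\ge c/\rho_k$, so that $\epsilon\sqrt{s_k}\to\infty$. In what follows $s\ge s_k$, and two parameters $K\ge1$ and $\delta\in(0,1)$ will be fixed at the end. The positive constants $c,C$ do not depend on $k,s,K,\delta$, and all estimates hold for $k$ large enough, depending on $K$ and $\delta$.

\step{1}{The two curves}
Given $s$, we write $z=\sqrt{2s}\,\xi$ with $\xi=(\xi_1,\xi')$, and we denote by $\av{\cdot}$ the average with respect to the standard Gaussian measure in $\xi\in\R^d$. For a function $h(s,z)$,
\begin{equation}\label{gauss}
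 \frac{\D}{\D s}\av{h}\,=\,\av{(\partial_s+\Delta)h}\,,\qquad s\av{\Delta h}\,=\,\frac12\av{(|\xi|^2-d)h}\,.
\end{equation}
We define $x_\pm(s)$ and $v_\pm(s)$ by
\begin{equation}\label{curves}
 \dot x_\pm\,=\,-f'(v_\pm)\,,\qquad f(v_\pm)\,=\,\av{f(U_\pm)}\,,\qquad U_\pm(s,z):=u\bigl(z+x_\pm(s)e_1\bigr)\,,
\end{equation}
where $f$ is inverted near $u_\pm$. By Lemma~\ref{l:flat}, $\av{f(u(z+ae_1))}\to0$ as $s\to\infty$, uniformly for $|a|/s$ in compact subsets of $(0,\infty)$. If $s_0$ is large, the solution of \eqref{curves} with $x_\pm(s_0)=-f'(u_\pm)s_0$ therefore exists for all $s\ge s_0$, and satisfies $v_\pm\to u_\pm$ and $x_\pm/s\to-f'(u_\pm)$. We set
\[
 w_\pm=U_\pm-v_\pm\,,\qquad q_\pm=f(U_\pm|v_\pm)\,,\qquad
 G\,=\,\frac1s\bigl(\Phi(z+x_+e_1)-\Phi(z+x_-e_1)\bigr)\,.
\]
Then $cw_\pm^2\le q_\pm\le Cw_\pm^2$ and $|G|\le C$. By Lemma~\ref{l:flat},
\begin{equation}\label{Glim}
 G\,\longrightarrow\,f'(u_-)u_--f'(u_+)u_+\qquad\hbox{as }s\to\infty\,,\hbox{ for fixed }\xi\,.
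\end{equation}
Finally, let $g$ be the component of $G$ orthogonal to the affine functions of $\xi$, in the Gaussian $L^2$ space.

\step{2}{Pointwise bounds}
We claim that
\begin{equation}\label{size}
 |g|+|w_\pm|\,\le\,C\epsilon(1+|\xi|^2)\,,\qquad |g-G+\av{G}|\,\le\,C\epsilon|\xi|\,.
\end{equation}
For $a,b=O(s)$, let $\Phi_{a,b}(z)=\Phi(z+be_1)-\Phi(z+ae_1)$. Both points lie in $Q_\rho$ with $\rho=C(\sqrt s+|z|)\ge\rho_k$, so that $|\nabla_y\Phi_{a,b}|\le2\epsilon\rho$. As $|\partial_x\Phi_{a,b}|\le C\le\epsilon\sqrt s$, we obtain
\begin{equation}\label{gradient}
 |\nabla\Phi_{a,b}(z)|\,\le\,C\epsilon(\sqrt s+|z|)\,.
\end{equation}
In particular $|\nabla_\xi G|\le C\epsilon(1+|\xi|)$, which gives the assertions about $g$.

By monotonicity, $U_-(s,z)$ lies between the averages of $u(x+\cdot,y)$ over the intervals $[2x_-,x_-]$ and $[x_-,x_-/2]$. By \eqref{gradient}, these averages differ from their values $m_1\ge m_2$ at $z=0$ by at most $C\epsilon(1+|\xi|^2)$. Take $a=2x_-$ and $b=x_-/2$. For $|\xi|\le1$, the values $u(z+ae_1)$ and $u(z+be_1)$ are close to $u_-$, where $f'>0$, so that
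\[
 m_1-m_2-C\epsilon\,\le\,u(z+ae_1)-u(z+be_1)\,\le\,-C\Delta\Phi_{a,b}(z)\,,
\]
by \eqref{steady}. Averaging against a fixed bump function of $\xi$, integrating by parts and using \eqref{gradient}, we find $m_1-m_2\le C\epsilon$. Thus $|U_--m_1|\le C\epsilon(1+|\xi|^2)$, and \eqref{curves} gives $|v_--m_1|\le C\epsilon$. This proves the bound on $w_-$, and $w_+$ is treated in the same way.

\step{3}{Two differential inequalities}
Let $\tau=\log s$. By \eqref{steady} and \eqref{curves}, we have $(\partial_s+\Delta)\Phi(z+x_\pm e_1)=q_\pm-\ell(v_\pm)$. In the variables $(\tau,\xi)$ this gives
\[
 \partial_\tau G\,=\,\frac12\bigl(-\Delta_\xi+\xi\cdot\nabla_\xi-2\bigr)G+q_+-q_--\ell(v_+)+\ell(v_-)\,.
\]
The operator $-\Delta_\xi+\xi\cdot\nabla_\xi$ acts as multiplication by $j$ on Hermite polynomials of degree $j$, and $g$ contains only degrees $j\ge2$. Hence
\begin{equation}\label{monneau}
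 \frac12\frac{\D}{\D\tau}\av{g^2}\,\ge\,\av{g\,(q_+-q_-)}\,.
\end{equation}

We shall only know the sign of $g$ where $w_\pm$ is not small, so we need to control the remaining region. Let $\chi(w)=\max(-\delta,\min(w,\delta))$ and
\[
 \cW\,=\,\sum_\pm\av{(1+|\xi|^2)w_\pm^2}\,,\qquad \cW_\delta\,=\,\sum_\pm\av{(1+|\xi|^2)\chi(w_\pm)^2}\,.
\]
We drop the index $\pm$ for a moment. Since $u$ is steady, $f'(U)\partial_sU=-f'(v)\Delta U$. It follows from \eqref{gauss} and \eqref{curves} that $f'(v)\dot v=\av{\Delta q}$, so that $s|\dot v|\le C\cW$. We define
\[
 \Theta(U,v)\,=\,\int_v^U\chi(a-v)\,\frac{f'(a)}{f'(v)}\dd a\,,\qquad \Theta^0(U,v)\,=\,\int_v^U\chi(a-v)\dd a\,.
\]
Then $|\Theta|\le Cw^2$, $|\Theta-\Theta^0|\le C\delta w^2$ and $|\partial_v\Theta|\le C\delta$. As $\partial_U\Theta\,\partial_sU=-\chi(w)\Delta U$, we have
\[
 (\partial_s+\Delta)\Theta\,=\,|\nabla\chi(w)|^2+\Delta(\Theta-\Theta^0)+\dot v\,\partial_v\Theta\,,
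\]
and \eqref{gauss} yields $\frac{\D}{\D\tau}\av{\Theta}\ge\frac12\av{|\nabla_\xi\chi(w)|^2}-C\delta\cW$. We apply to $h=\chi(w)$ the inequality
\[
 \av{(1+|\xi|^2)h^2}\,\le\,C\bigl(\av{|\nabla_\xi h|^2}+\av{h}^2\bigr)\,,
\]
which follows from the Gaussian Poincar\'e inequality and an integration by parts. To bound the mean, note that $f'(v)\av{w}=-\av{q}$ by \eqref{curves} and that $|\chi(w)-w|\le w^2/\delta$. Thus $\av{\chi(w)}^2\le C\delta^{-2}\cW^2\le\delta\cW$, because $\cW\le C\epsilon^2$ by \eqref{size}. Summing over both signs, we arrive at
\begin{equation}\label{entropy}
 \frac{\D}{\D\tau}\av{\Theta_++\Theta_-}\,\ge\,c\,\cW_\delta-C\delta\,\cW\,.
\end{equation}

\step{4}{The sign of the source}
We claim that
\begin{equation}\label{sign}
 \pm g\,\ge\,c\qquad\hbox{at all points where }\ \epsilon|\xi|^2\le K\ \hbox{ and }\ |w_\pm|>\delta\,.
\end{equation}
It suffices to consider an arbitrary sequence of such points $(s,z)$, indexed by $k$, and to argue along a subsequence. We treat the minus sign. Let $r=(s/\epsilon)^{1/2}$. Then $|z|\le\sqrt{2K}\,r$ and $r/s\to0$, so that $x/s\to0$, and we can assume that $y/r\to\eta_0$. The functions
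\[
 \Psi_k(a,\eta)\,=\,s^{-1}\bigl(\Phi(sa,r\eta)-\Phi(0,r\eta)\bigr)
\]
are concave in $a$ and, by \eqref{gradient}, locally uniformly Lipschitz. Let $\Psi$ be a limit point. Then $\partial_a\Psi_k\to\partial_a\Psi$ almost everywhere. By \eqref{steady} and Lemma~\ref{l:flat},
\[
 f(\partial_a\Psi_k)\,=\,s^{-1}\partial_a^2\Psi_k+\Delta_\eta\bigl(r^{-2}\Phi(sa,r\eta)\bigr)\,\longrightarrow\,0
\]
in the sense of distributions, since $s/r^2\to0$. So $\partial_a\Psi(\cdot,\eta)$ is a nonincreasing function with values in $\{u_-,u_+\}$ for almost every $\eta$, hence for every $\eta$ by continuity of $\Psi$.

As $v_-\to u_-=\sup u$, the condition $|w_-|>\delta$ means that $U_-<v_--\delta$. For $a>-f'(u_-)$ we thus have $\partial_a\Psi(a,\eta_0)\le u_--\delta$, which forces $\partial_a\Psi(a,\eta_0)=u_+$. Therefore $G(s,z)\to(f'(u_-)-f'(u_+))u_+$. Using \eqref{Glim} and \eqref{size}, we conclude that $g(s,z)\to-f'(u_-)(u_--u_+)<0$. With the plus sign, the limit is $-f'(u_+)(u_--u_+)>0$. This proves \eqref{sign}.

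We can now estimate the right-hand side of \eqref{monneau}. On the set considered in \eqref{sign}, we have $\pm gq_\pm\ge c\epsilon K^{-1}(1+|\xi|^2)w_\pm^2$. Elsewhere, either $w_\pm=\chi(w_\pm)$ or $\epsilon|\xi|^2>K$, and we use the bound \eqref{size} on $g$. This gives
\[
 \frac12\frac{\D}{\D\tau}\av{g^2}\,\ge\,\epsilon\Bigl(\frac cK\,\cW-C\cW_\delta-Ce^{-K/(4\epsilon)}\Bigr)\,.
\]
We add a suitable multiple of \eqref{entropy} and we take for $\delta$ a small multiple of $1/K$, so that
\begin{equation}\label{main}
 \frac{\D}{\D\tau}\Bigl(\av{g^2}+C\epsilon\av{\Theta_++\Theta_-}\Bigr)\,\ge\,\epsilon\Bigl(\frac cK\,\cW-Ce^{-K/(4\epsilon)}\Bigr)\,.
\end{equation}

\step{5}{A lower bound on $\cW$}
Let $r=r_k\ge\sqrt{s_k}$ be any sequence of scales. By \eqref{Adiff}, the function $(P-A_r)/(\epsilon r)$ is bounded by $C\lambda\log(2\lambda)$ on $Q_{\lambda r}$ for all $\lambda\ge1$. Along a subsequence, Lemma~\ref{l:harm} provides affine maps $A_\pm$. For any $\theta>0$ we eventually have $\theta r\ge\rho_k$, hence $|P(\theta^2r^2,0)-P(-\theta^2r^2,0)|\le2\epsilon\theta r$. It follows that $A_+(0)=A_-(0)$, so that $A_+(y)-A_-(y)=Ny$ for some matrix $N$. At time $s=r^2$, \eqref{harmlim} gives $\epsilon^{-1}\nabla_\xi G\to(0,2N\xi')$, and the convergence is dominated by Step~2. So $N$ is symmetric and $\epsilon^{-1}g\to\xi'\cdot N\xi'-\tr N$. Denoting by $|N|$ the Frobenius norm, we obtain
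\begin{equation}\label{Nlim}
 \epsilon^{-2}\av{g^2}\big|_{s=r^2}\,\longrightarrow\,2|N|^2\,,\qquad \limsup_{k\to\infty}\,\epsilon^{-1}E(r)\,\le\,|N|\,,
\end{equation}
where the second assertion follows directly from \eqref{harmlim}. In view of \eqref{contra}, we thus have $\av{g^2}\ge(\frac12-o(1))\epsilon^2$ at $s=s_k$. Let $s_k^*$ be the first time after $s_k$ at which $\av{g^2}=\epsilon^2/8$. It is finite by \eqref{Glim}. We claim that, for some $K_0\ge1$ independent of $K$ and $\delta$,
\begin{equation}\label{lower}
 \cW\,\ge\,e^{-K_0/\epsilon}\qquad\hbox{whenever}\quad s_k\le s\le\epsilon s_k^*\,.
\end{equation}

Again we take a sequence of such times and argue along a subsequence. We apply the above to $r=(s/\epsilon)^{1/2}$. Since $r^2\in[s_k,s_k^*]$, \eqref{Nlim} gives $|N|\ge1/4$. So $N$ has a unit eigenvector $n$ whose eigenvalue $\lambda$ satisfies $|\lambda|\ge1/(4\sqrt d)$. By \eqref{harmlim}, at time $s$,
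\[
 r\,n\cdot\nabla_yG\,=\,\frac{U_--U_+}{u_--u_+}\ \frac{\lambda\,n\cdot y}{r}+o(1)\,,
\]
uniformly for bounded $z/r$. We integrate this relation along the segments $z=r(z^\perp+a(0,n))$, where $0\le a\le a_0$, and $z^\perp$ is orthogonal to $(0,n)$ with $|z^\perp|\le1$. Since $|G|\le C$, we get $\int_0^{a_0}(U_--U_+)\,a\dd a\le C$ for large $k$, with $C$ independent of $a_0$. Recall that $U_-\ge U_+$. If $a_0$ is a sufficiently large constant, then on each segment the set of $a$ for which $U_--U_+\le(u_--u_+)/2$ has measure at least $1$. At these points $w_-^2+w_+^2\ge c$. They fill a volume at least $cr^d$ in the ball $|z|\le(a_0+1)r$, hence have Gaussian measure at least $c\,e^{-(a_0+1)^2/(4\epsilon)}$. This proves \eqref{lower}.

\step{6}{Conclusion}
We fix $K=8K_0$ and integrate \eqref{main} from $s_k$ to $s_k^*$. By \eqref{lower}, the right-hand side is nonnegative except on an interval of length at most $\log(1/\epsilon)$ in the variable $\tau$, where it is bounded below by $-Ce^{-2K_0/\epsilon}$. Moreover $\epsilon\av{\Theta_\pm}=O(\epsilon^3)$ by \eqref{size}. We obtain
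\[
 \frac{\epsilon^2}8\,=\,\av{g^2}\big|_{s=s_k^*}\,\ge\,\av{g^2}\big|_{s=s_k}-C\epsilon^3\,\ge\,\Bigl(\frac12-o(1)\Bigr)\epsilon^2\,.
\]
This contradiction concludes the proof of Proposition~\ref{p:decay}. \qed

\section{Convergence to shocks for almost all times}\label{s:5}

Concavity rules out nontrivial recurrence in every direction of space-time.

\begin{prop}\label{p:measure}
Let $e\in\R^{1+d}$, and let $\mu$ be a Borel probability measure on $\cE_M$ which is invariant under all translations parallel to $e$. Then $\partial_eu\equiv0$ for $\mu$-almost every $u$.
\end{prop}

\begin{proof}
By Proposition~\ref{p:rep},
\[
 \partial_e^2\Phi(0)\,=\,\lim_{R\to\infty}\int_{-R}^0\partial_e^2u(0,x,0)\dd x\,,
\]
and the integrals are bounded uniformly in $R$ and in $u\in\cE_M$. Each of them has zero mean with respect to $\mu$, by invariance. The nonpositive function $u\mapsto\partial_e^2\Phi(0)$ therefore vanishes $\mu$-almost everywhere. Since $D^2\Phi\le0$, we have
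\begin{equation}\label{CS}
 (\partial_eu)^2\,=\,(\partial_e\partial_x\Phi)^2\,\le\,|\partial_xu|\,|\partial_e^2\Phi|\,,
\end{equation}
so that $\partial_eu(0)=0$ almost surely. The same holds at each point of a countable dense set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:times}]
By Theorem~\ref{t:steady}, $\Sigma_M$ is the set of all steady states bounded by $M$, and is thus compact. Assume that \eqref{aatimes} fails along solutions $u_k$ and times $T_k\to\infty$. We replace $u_k(t)$ by $u_k(1)$ for all $t\le1$. The time translates of these functions then lie in a fixed compact subset of $C^0_{\rm loc}(\R^{1+d})$, and the probability measures
\[
 \mu_k\,=\,\frac1{T_k}\int_0^{T_k}\delta_{u_k(t+\cdot,\cdot)}\dd t
\]
have a weak limit point $\mu$. This measure is carried by $\cE_M$, is invariant under time translations, and gives positive mass to the closed set $\{u\,;\,\dist(u(0),\Sigma_M)\ge\epsilon\}$. But $\mu$ is carried by steady states according to Proposition~\ref{p:measure}, which is a contradiction. This proves \eqref{aatimes}, and it follows that $\omega_0(u_0)$ meets $\Sigma_M$.

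If $u\in\cE_M$, the function $\partial_t\Phi$ is bounded and monotone in $t$, so that \eqref{CS} gives $\int_\R(\partial_tu(t,z))^2\dd t<\infty$ for every $z$. As $\partial_t^2u$ is bounded, $\partial_tu(t,z)\to0$ as $t\to\pm\infty$. All limit points of $u(t)$ are therefore steady states.
\end{proof}

\section{Entire solutions beyond shocks}\label{s:6}

In this section $d=2$. To prove Theorem~\ref{t:lump}, we superpose more and more weak shocks, in such a way that the shocks of appreciable strength become parallel to the $x$-axis at infinity. As is clear from \eqref{planar}, such shocks have small gradients.

Fix a bounded interval $J=(\alpha,\beta)$ and an increasing diffeomorphism $p:J\to\R$ such that $p''/f''$ is strictly increasing. For instance, one can take $p''(v)=\bigl((\beta-v)^{-3}-(v-\alpha)^{-3}\bigr)f''(v)$, with $p'=1$ at the midpoint of $J$. For $v\in J$ we set
\[
 \gamma(v)\,=\,\bigl(-f(v),v,p(v)\bigr)\in\R^3\,,
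\]
so that $\gamma(v)\cdot\zeta$ is a potential of the constant solution $v$. If $F\subset J$ is finite and $\Phi$ is any potential on $\R^3$ with $D\Phi\in\conv\gamma(F)$, then almost surely
\begin{equation}\label{vertex}
 V\in F\qquad\hbox{and}\qquad D\Phi(\zeta_s)\,\longrightarrow\,\gamma(V)\,.
\end{equation}
Indeed, the bounded martingale $D\Phi(\zeta_s)$ converges to a point of $\conv\gamma(F)$ whose first two coordinates are $(-f(V),V)$, by Remark~\ref{r:lip}. As $f$ is strictly convex, this point belongs to $\gamma(F)$.

We first construct mergers of finitely many shocks using sub- and supersolutions, as is done in \cite{HN} for the Fisher--KPP equation. See \cite{Se1,BCS} for mergers on the line.

\begin{lem}\label{l:merger}
Let $F\subset J$ be finite, and let $l_v(\zeta)=\gamma(v)\cdot\zeta+b_v$ for $v\in F$, where $b_v\in\R$. If $\lambda>0$ is small enough, depending only on $F$, the equation $\partial_t\Phi+f(\partial_x\Phi)=\Delta\Phi$ has a unique solution on $\R^3$ with bounded gradient such that
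\begin{equation}\label{sandwich}
 \underline\Phi\,:=\,-\frac1\lambda\log\sum_{v\in F}e^{-\lambda l_v}\,\le\,\Phi\,\le\,\min_{v\in F}l_v\,=:\,\overline\Phi\,.
\end{equation}
It does not depend on $\lambda$, and it satisfies $D\Phi\in\conv\gamma(F)$.
\end{lem}

\begin{proof}
The function $\overline\Phi$ is a supersolution. If averages and variances are taken over $F$ with weights proportional to $e^{-\lambda l_v}$, then
\[
 \partial_t\underline\Phi+f(\partial_x\underline\Phi)-\Delta\underline\Phi\,=\,f(\av{v})-\av{f(v)}+\lambda\bigl(\Var v+\Var p(v)\bigr)\,\le\,0
\]
for small $\lambda$. The solutions with data $\overline\Phi$ at time $-T$ are uniformly Lipschitz in space and satisfy \eqref{sandwich}. Letting $T\to\infty$, we obtain a solution on $\R^3$. Any solution as in the lemma is concave by Remark~\ref{r:lip} and stays at a bounded distance from $\overline\Phi$, so that $D\Phi\in\conv\gamma(F)$.

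Let $\Phi$ and $\tilde\Phi$ be two such solutions, and let $L$ be associated with $u=\partial_x\Phi$. Then $L(\Phi-\tilde\Phi)=f(\partial_x\tilde\Phi|u)\ge0$, so that $(\Phi-\tilde\Phi)(\zeta_s)$ is a bounded supermartingale. By \eqref{vertex} we have $V\in F$, and
\[
 (l_v-l_V)(\zeta_s)\,=\,sf(v|V)+o(s)\,\longrightarrow\,+\infty\qquad\hbox{for }v\in F\setminus\{V\}\,.
\]
Hence $(\overline\Phi-\underline\Phi)(\zeta_s)\to0$, for any value of $\lambda$. The supermartingale thus tends to zero, so that $\Phi\ge\tilde\Phi$. By symmetry, $\Phi=\tilde\Phi$.
\end{proof}

Suppose now that we enlarge $F$ to a finite set $F'$, keeping the old constants $b_v$ and setting $b_v=b$ for $v\in F'\setminus F$. Let $\Phi^b$ be the new solution and $u^b=\partial_x\Phi^b$. By compactness and uniqueness, $\Phi^b\to\Phi$ in $C^\infty_{\rm loc}$ as $b\to+\infty$. The point is that we also control $u^b$ far from the origin.

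\begin{lem}\label{l:far}
For every $\kappa>0$ there is a finite set $F_\kappa\subset J$ with the following property. If $F'\supset F\supset F_\kappa$, there exists $R>0$ such that
\[
 u^b(\zeta)-u^b(\zeta+e_1)\,\le\,\kappa\qquad\hbox{whenever}\quad b\ge R\ \hbox{ and }\ |\zeta|\ge R\,.
\]
\end{lem}

\begin{proof}
Let $C_0$ be a bound on $|\partial_yu|$ for entire solutions with values in $J$, and let $\kappa'=\kappa/(2+2C_0)$. For a unit vector $e\in\R^3$, we define
\[
 J_e\,=\,\Bigl\{v\in J\,;\,\gamma(v)\cdot e\le\min_{v'\in F}\gamma(v')\cdot e\Bigr\}\,.
\]
We claim that, if $F$ is sufficiently dense in $J$, then for all $e$
\begin{equation}\label{steep}
 v-v'\,\le\,\kappa'\bigl(1+p(v)-p(v')\bigr)\qquad\hbox{for all }v\ge v'\hbox{ in }J_e\,.
\end{equation}
Indeed, a pair violating this inequality satisfies $v-v'>\kappa'$ and $p(v)-p(v')<(\beta-\alpha)/\kappa'$, and so lies in a fixed compact subset of $J$. If the claim were false, we would find in the limit a unit vector $e=(e_t,e_x,e_y)$ such that $\gamma\cdot e$ attains its minimum over $J$ at two distinct points. Then $(\gamma\cdot e)'$ has three zeros, and $(\gamma\cdot e)''=e_yp''-e_tf''$ has two. By our choice of $p$ this forces $e_t=e_y=0$, in which case $\gamma\cdot e$ has no minimum in $J$. This proves \eqref{steep} and defines $F_\kappa$.

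If the conclusion fails, there exist $b_j\to\infty$ and points $\zeta^j\to\infty$ at which it is violated. We can assume that $\zeta^j/|\zeta^j|\to e$, and that the translates $\Phi^{b_j}(\zeta^j+\cdot)-\Phi^{b_j}(\zeta^j)$ converge to a potential $\hat\Phi$ of an entire solution $\hat u$, with $D\hat\Phi\in\conv\gamma(F')$. By concavity and \eqref{sandwich},
\[
 D\Phi^{b_j}(\zeta)\cdot\zeta\,\le\,\Phi^{b_j}(\zeta)-\Phi^{b_j}(0)\,\le\,\min_{v\in F}\gamma(v)\cdot\zeta+C\,.
\]
Evaluating at a bounded distance from $\zeta^j$ and dividing by $|\zeta^j|$, we get $D\hat\Phi\cdot e\le\min_F\gamma\cdot e$ everywhere. By \eqref{vertex}, the limits $V\ge V'$ along the characteristics of $\hat u$ issued from $0$ and $e_1$ belong to $J_e$. Taking expectations in \eqref{steep}, we obtain
\[
 \hat u(0)-\hat u(e_1)\,\le\,\kappa'\bigl(1+\partial_y\hat\Phi(0)-\partial_y\hat\Phi(e_1)\bigr)\,\le\,\kappa'(1+C_0)\,=\,\kappa/2\,.
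\]
This contradicts the choice of $\zeta^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:lump}]
Choose increasing finite sets $F^k\supset F_{1/k}$ with at least two elements, and let $u_1$ be the nonconstant entire solution associated with $F^1$ and $b_v=0$. Fix a small $\eta>0$. Given $u_k$, we apply Lemma~\ref{l:far} with $F=F^k$ and $F'=F^{k+1}$. This provides a radius $R_k$, which we take larger than $k$ and than the previous radii. We then define $u_{k+1}=u^b$, where $b\ge R_k$ is so large that $|u_{k+1}-u_k|\le2^{-k}\eta$ for $|\zeta|\le R_k+1$.

The sequence $u_k$ converges locally uniformly to an entire solution $u$, which is nonconstant if $\eta$ is small. Comparing $u$ with $u_{k+1}$, we find
\[
 0\,\le\,u(\zeta)-u(\zeta+e_1)\,\le\,\frac1k+2^{1-k}\eta\qquad\hbox{for}\quad R_k\le|\zeta|\le R_{k+1}\,.
\]
So any limit of translates of $u$ by vectors going to infinity is independent of $x$, hence constant. This means that $\nabla u\to0$ at infinity.
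\end{proof}

\begin{rem}\label{r:Y}
Take for $F$ three values such that the points $(v,p(v))$ are not aligned. The functions $l_v$ then have the same derivative in some direction $e$ with $e_t=1$, and uniqueness in Lemma~\ref{l:merger} shows that $\partial_eu=0$. This gives a nonplanar traveling wave, made of three shocks meeting at a point. So Theorems~\ref{t:steady} and \ref{t:times} do not extend as stated to frames with a transverse velocity. In such frames, Proposition~\ref{p:measure} still gives convergence to the set of traveling waves for almost all times.
\end{rem}

\section{Discussion}\label{s:7}

We have shown that constants and planar shocks govern the dynamics of \eqref{SCL} in every dimension. They are the only bounded steady states, they carry all time-invariant probability measures on $\cE_M$, and every bounded solution stays locally near them for almost all times. What is lost when $d\ge2$ is the guarantee that a nonconstant entire solution produces a shock, since a front can flatten by turning parallel to the direction of convection.

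Several questions remain. Our proof of \eqref{aatimes} is by compactness and gives no rate. Proposition~\ref{p:rep} describes all entire solutions but does not parametrize them. When $\nabla_y\Phi$ is bounded, the law of the limit of $\nabla\Phi(\zeta_s)$ is a natural candidate for a parameter, but the construction of Section~\ref{s:6} indicates that unbounded transverse slopes must be allowed. We also do not know whether there exist data $u_0$ for which $\omega(u_0)$ contains a nonconstant function but no planar shock.

Finally, our results are restricted to convex fluxes with a fixed direction. The derivation of the identities \eqref{rep} does not use the sign of $f''$, and we expect Theorem~\ref{t:steady} to hold for nonconvex $f$, at least in the absence of sonic states. For a general flux $f:\R\to\R^d$, on the other hand, no potential is available, and the classification of steady states is left open.

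\end{document}
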